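\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{remarks}[theo]{Remarks}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
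\newcommand{\fA}{\mathfrak A}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\noi}{\noindent}

\begin{document}

\title{Class fields of totally real fields in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the abelian extensions of a totally real field can be constructed in expected time polynomial in the degree and in the logarithm of the norm of the conductor. The result is unconditional. The only special values used are those at $s=0$ of Stickelberger elements of cyclotomic extensions, and they do not depend on the conductor.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a totally real field $F$ with degree $n$ and discriminant $\Delta_F$. Class field theory describes a finite abelian extension $H/F$ by a finite set $S$ of primes containing those that ramify, a group $G\cong\Gal(H/F)$, and the Artin map
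\[
\fp\longmapsto \sigma_\fp\in G,\qquad \fp\notin S .
\]
The task of explicit class field theory is to pass from these data to an equation for $H$.

Dasgupta and Spie{\ss} \cite{DS} used the Eisenstein cocycle to give a conjectural formula for the Gross--Stark units of $H$. Dasgupta and Kakde \cite{DK} proved a version of that formula and obtained analytic generators for the maximal abelian extension of $F$. These generators are very large. The valuations of a Gross--Stark unit are partial zeta values at $s=0$, and by the functional equation these grow roughly like $\Norm(\ff)^{1/2}$, where $\ff$ is the conductor. So the unit has exponentially many digits in terms of $\log\Norm(\ff)$. Kummer theory has the opposite defect. It copes with large conductors, but for a cyclic extension of degree $m$ it requires the class group and units of $F(\mu_m)$, and no classical algorithm is known to find those in time polynomial in $m$.

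We remove both obstacles. To \emph{construct} $H$ will mean the following. We are given $F$, $S$, $G$ and a procedure that returns $\sigma_\fp$ for a prime $\fp\notin S$. We must output the minimal polynomial over $F$ of a generator $\theta$ of $H$, and each $g\theta$ for $g\in G$ as a polynomial in $\theta$. No condition is imposed at the infinite places. Remark \ref{remark:oracle} explains how the procedure is obtained from local data. Put $N_S=\prod_{\fp\in S}\Norm(\fp)$. Our algorithms use random bits, but their output is always correct. The main result is:

\begin{ithm}\label{main}
For every $n$ there is an algorithm that constructs any finite abelian extension $H$ of any totally real field $F$ of degree $n$ in expected time polynomial in
\[
\Delta_F,\qquad [H:F]\qquad\text{and}\qquad \log N_S .
\]
\end{ithm}

For a fixed field $F$ this is polynomial time in the usual sense, since the input lists the primes of $S$ and the output has at least $[H:F]$ coefficients. As far as we know, no such result was available for any base field other than $\bQ$, even under the generalized Riemann hypothesis.

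For extensions of odd degree we can also let the degree of $F$ grow and replace $\Delta_F$ by its logarithm, provided that one zeta value is supplied for each cyclic factor of $G$. For a CM field $K$ with maximal real subfield $K^+$ put $L(s,\eta_K)=\zeta_K(s)/\zeta_{K^+}(s)$. For a number field $E$ let $\kappa(E)$ be the maximum of $2$ and of the numbers $1/(1-\beta)$, where $\beta$ runs through the zeros of $\zeta_E$ in the interval $(0,1)$. The Riemann hypothesis for $\zeta_E$ implies $\kappa(E)=2$.

\begin{ithm}\label{uniform}
There is a single algorithm with the following property. Let $F$ be totally real of any degree and let $G=\prod_j\bZ/m_j\bZ$ with odd prime powers $m_j>1$. Put $K_j=F(\mu_{m_j})$. If the rational numbers $L(0,\eta_{K_j})$ are added to the input, the algorithm constructs $H$ in expected time polynomial in
\[
\log\Delta_F,\qquad [H:F],\qquad \log N_S\qquad\text{and}\qquad \max_j\kappa(K_j).
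\]
\end{ithm}

This gives unconditional results for base fields of exponentially large discriminant.

\begin{icor}\label{cyclotomic}
The abelian extensions $H/F$ of odd degree of a real abelian field $F$ of conductor $f$ can be constructed in expected time polynomial in $f$, $[H:F]$ and $\log N_S$.
\end{icor}

To describe the method, suppose that $H/F$ is cyclic of odd prime power degree $m$ and put $K=F(\mu_m)$. Then $HK=K(\alpha^{1/m})$. Since $F$ is totally real, $\alpha$ can be taken in the norm one group
\[
K^1=\{\alpha\in K^*\mid \alpha\bar\alpha=1\}.
\]
This group contains no unit of infinite order. An element of $K^1$ is therefore determined by its ideal up to a root of unity, and a theorem of Lenstra and Silverberg \cite{LS} recovers it in polynomial time. What remains is to find the ideal of $\alpha$. That amounts to extracting $m$-th roots in the class group $C$ attached to $K^1$, which is in general exponentially large.

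The zeta values enter at this point. The order of $C$ is $L(0,\eta_K)$ times an elementary factor, with no regulator (Lemma \ref{lemma:classnumber}). Once the order is known, the relevant Sylow subgroup of $C$ can be determined and certified in polynomial time (Prop.\ \ref{prop:selmer}). The order has polynomially many digits, but it is a product of character values of Stickelberger elements, and these have polynomial \emph{magnitude}. By their integrality they can be found by rounding (Prop.\ \ref{prop:zeta}). They belong to $K/F$ and not to $H/F$, so the conductor of $H$ does not affect them.

If $m$ is even there may be no Kummer generator in $K^1$. In section \ref{subsection:even} we compute the obstruction and remove it by a quadratic twist chosen from an explicit set.

\begin{remark}
(a) The Kummer theoretic algorithms are described in \cite{Fieker, CS}. Under the extended Riemann hypothesis the class and unit groups that they need can be found in subexponential time \cite{BPW}. Quantum algorithms for these groups and for related class field problems are given in \cite{EH, BS}. For analytic constructions over totally real fields see \cite{DK, RX} and, conditionally on Stark's conjecture, \cite{Roblot}.

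\noi (b) The theorem of \cite{LS} develops an idea of Gentry and Szydlo \cite{GS}; see also Kirchner \cite{Kirchner}. For $F=\bQ$ the Kummer generators come from Jacobi sums, whose ideals are known in advance by Stickelberger's theorem. Buhler and Koblitz \cite{BK} recovered Jacobi sums from their ideals by lattice reduction. The observation that the Gentry--Szydlo method does this in polynomial time is, to our knowledge, due to Lenstra. The detection of powers by residue symbols is Adleman's device from the number field sieve \cite{BLP}, and it is commonly used to saturate unit groups \cite{BFHP}.

\noi (c) We do not treat base fields with a complex place, and we do not remove the use of random bits. See Remarks \ref{remarks:final}.
\end{remark}

\paragraph{Notation.}
For a number field $E$ we write $\mathcal O_E$, $\Delta_E$, $h_E$, $\mu_E$ and $G_E$ for its ring of integers, discriminant, class number, group of roots of unity and absolute Galois group. The absolute norm is denoted by $\Norm$. A prime always means a finite place.

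In an algorithm, a base field or CM field $E$ is given by the multiplication table of $\mathcal O_E$ on a $\bZ$-basis. The degree of $E$, $\log|\Delta_E|$ and $\log h_E$ are polynomially bounded in the length of the table. Conversely, after lattice reduction the length is polynomial in $2+\log|\Delta_E|$, and we assume this for $F$. Ideals are given by Hermite bases. A call to the procedure for $\sigma_\fp$ counts as one step. We use the following standard facts, all uniform in the field (see \cite{Lenstra, BL, LLL, AKS}).
\begin{itemize}
\item Linear algebra over $\bZ$ and $\bZ/m\bZ$, LLL reduction, ideal arithmetic, and the computation of valuations and residues at a given prime take polynomial time.
\item Polynomials over number fields can be factored in polynomial time. Hence so can the computation of roots, roots of unity, automorphisms, fixed fields and primitive elements be carried out.
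\item Given an order and a prime number $p$, an overorder that is maximal at $p$ can be found in polynomial time.
\item Primality can be tested in polynomial time, and the primes of $E$ above a prime number can be found in expected polynomial time.
\end{itemize}

\section{The class group of the norm one torus}
\label{section:torus}

In this section $K$ is a CM field of degree $D=2d$, and a bar denotes complex conjugation. Let $w=\sharp\mu_K$ and let $t$ be the number of primes of $K^+$ that ramify in $K$. Let $\cI$ be the group of fractional ideals $\fa$ of $K$ with $\fa\bar\fa=\mathcal O_K$. It is free abelian, with one generator $\fP/\bar\fP$ for each prime of $K^+$ that splits in $K$. Put
\[
C=\cI/\{(\alpha)\mid\alpha\in K^1\}.
\]
By Kronecker's theorem the kernel of $K^1\to\cI$ is $\mu_K$. If $\gamma^m\in K^1$ with $\gamma\in K^*$, then $\gamma\bar\gamma$ is a totally positive root of unity and so equals $1$. Hence
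\begin{equation}\label{saturated}
K^1\cap (K^*)^m=(K^1)^m\qquad\text{for all }m\ge1.
\end{equation}

\subsection{The order of $C$}

The next lemma is a case of the class number formula for tori \cite{Shyr}. We include the proof because we need the exact power of $2$.

\begin{lemma}\label{lemma:classnumber}
The map $\fb\mapsto\fb/\bar\fb$ induces a surjection $\Cl(K)\to C$, and
\[
\sharp C=\frac{w\,L(0,\eta_K)}{2^{d+t-1}}.
\]
\end{lemma}

\begin{proof}
Let $I$ and $P$ be the groups of fractional and principal ideals of $K$. Let $I'$, $P'$ be their subgroups of invariant ideals, and let $I^+$, $P^+$ be the groups of fractional and principal ideals of $K^+$. The map $\fb\mapsto\fb/\bar\fb$ sends $I$ onto $\cI$ with kernel $I'$. By Hilbert's Theorem 90 it sends $P$ onto the image of $K^1$. Thus $C\cong I/I'P$ and $\sharp C=h_K/[I':P']$.

Put $q=[\mathcal O_K^*:\mu_K\mathcal O_{K^+}^*]$. The group of quotients $\epsilon/\bar\epsilon$ with $\epsilon\in\mathcal O_K^*$ contains $\mu_K^2$ with index $q$. Therefore $P'/P^+\cong H^1(\Gal(K/K^+),\mathcal O_K^*)$ has order $2/q$. Since $[I':I^+]=2^t$ we obtain $[I':P']=2^{t-1}q\,h_{K^+}$. The analytic class number formula reads $L(0,\eta_K)=2^dh_K/(q\,w\,h_{K^+})$, and the assertion follows.
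\end{proof}

\subsection{Computing in $C$}

We use the following special case of \cite[Thm.\ 1.3]{LS}.

\begin{theo}[Lenstra--Silverberg]\label{theo:LS}
There is a deterministic polynomial time algorithm that, given a CM field $K$ and $\fa\in\cI$, decides whether $\fa=(\alpha)$ for some $\alpha\in K^1$, and if so finds such an $\alpha$.
\end{theo}

We have to apply this to products with exponentially large exponents. Their generators are too long to write down, but we only need them modulo $m$-th powers.

\begin{lemma}\label{lemma:powers}
Given $K$, an integer $m\ge1$, ideals $\fa_1,\dots,\fa_s\in\cI$ and $x\in\bZ^s$, one can decide whether $\fa^x:=\prod_i\fa_i^{x_i}$ has a generator $u\in K^1$, and if so compute an element of $u\,(K^1)^m$ for one such $u$. The time is polynomial in $m$ and the length of the input, with $x$ written in binary.
\end{lemma}

\begin{proof}
Call an ideal in $\cI$ \emph{reduced} if it equals $\fc/\bar\fc$ for an integral ideal $\fc$ with $\Norm(\fc)\le 2^{D^2}|\Delta_K|^{1/2}$. The length of a reduced ideal is polynomial in that of $K$. Any $\fa\in\cI$ equals $\fb/\bar\fb$ with $\fb=\fa\cap\mathcal O_K$. The lattice $\fb^{-1}$ with the form $\Tr(y\bar y)$ has Gram determinant $|\Delta_K|\Norm(\fb)^{-2}$. Let $y$ be the first vector of an LLL-reduced basis. By the inequality of arithmetic and geometric means, the integral ideal $\fc=y\fb$ satisfies the bound above. Thus $\fa=(\bar y/y)\cdot\fc/\bar\fc$ writes $\fa$, in polynomial time, as an element of $K^1$ times a reduced ideal.

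Now evaluate $\fa^x$ by a polynomial number of squarings and multiplications by the $\fa_i^{\pm1}$. Store each intermediate result in the form
\[
\Big(\prod_j\gamma_j^{e_j}\Big)\,\fr,\qquad \gamma_j\in K^1,\quad \fr\text{ reduced},
\]
without expanding the product. A step reduces $\fr^2$ or $\fr\fa_i^{\pm1}$ and appends one new $\gamma_j$. A squaring also doubles the earlier exponents. The length of the new $\gamma_j$ has a polynomial bound that is the same for all steps.

At the end apply Theorem \ref{theo:LS} to $\fr$. If $\fr$ has no generator in $K^1$ then neither has $\fa^x$. If $\fr=(\gamma)$ with $\gamma\in K^1$, then $u=\gamma\prod_j\gamma_j^{e_j}$ generates $\fa^x$. Reduce the $e_j$ modulo $m$ and expand.
\end{proof}

\section{Kummer generators of absolute value one}
\label{section:kummer}

Let $F$ be totally real of degree $n$ and let $m>1$ be a power of a prime number $\ell$. Let $S$ be a finite set of primes of $F$ containing those above $\ell$, and let
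\[
\chi\colon G_F\longrightarrow\bZ/m\bZ
\]
be a continuous homomorphism that is unramified at the primes outside $S$. If $\ell$ is odd put $M=m$. If $\ell=2$ let $M$ be the smallest power of $2$ with $M\ge 2m$ and $M>4n$. In both cases $K=F(\mu_M)$ is a CM field. Fix a primitive $m$-th root of unity $\zeta\in K$.

The \emph{Kummer generator} of $\chi$ is the class $\alpha_\chi\in K^*/(K^*)^m$ defined by
\[
\tau(\alpha_\chi^{1/m})=\zeta^{\chi(\tau)}\alpha_\chi^{1/m}\qquad\text{for all }\tau\in G_K .
\]
It lies in the group $K(S,m)$ of classes whose valuation is divisible by $m$ at every prime of $K$ not above $S$. By \eqref{saturated} we may view $K^1/(K^1)^m$ as a subgroup of $K^*/(K^*)^m$. We define the \emph{Selmer group}
\[
V_S=K(S,m)\cap K^1/(K^1)^m .
\]

\subsection{Odd degree}

\begin{prop}\label{prop:odd}
If $m$ is odd then $\alpha_\chi\in V_S$.
\end{prop}

\begin{proof}
Let $\alpha$ represent $\alpha_\chi$, let $\gamma^m=\alpha$, and let $c\in G_F$ be a complex conjugation. For $\tau\in G_K$ we have
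\[
\frac{\tau(c\gamma)}{c\gamma}=c\Big(\frac{c^{-1}\tau c\,\gamma}{\gamma}\Big)=c(\zeta^{\chi(\tau)})=\zeta^{-\chi(\tau)}.
\]
Hence $\bar\alpha\equiv\alpha^{-1}$ modulo $m$-th powers. So $\alpha_\chi$ is also represented by $(\alpha/\bar\alpha)^{(m+1)/2}\in K^1$.
\end{proof}

\subsection{Even degree}
\label{subsection:even}

Assume that $\ell=2$. Then $K=K^+(i)$, and $K^+/F$ is cyclic of $2$-power degree. It is nontrivial because $[\bQ(\mu_M)^+:\bQ]=M/4>n$. Let $F_1$ be the quadratic extension of $F$ in $K^+$, and put $n_1=2n$ and $E=F_1(i)$. As $E/F$ is a quartic extension unramified at the odd primes, we have $|\Delta_E|\ll_n\Delta_F^4$. For an integral ideal $\fb$ of $F_1$ put
\[
\cD(\fb)=\big\{\delta\in\fb\setminus\{0\}\ \big|\ |\delta|_v^{\,n_1}\le\Norm(\fb)\,|\Delta_E|^{1/2}\text{ for all real places }v\text{ of }F_1\big\}.
\]
Let $\cD$ be the union of the sets $\cD(\fb)$, where $\fb$ is the unit ideal or a prime above $S$. Let $S'$ consist of $S$ and of the primes of $F$ whose residue characteristic is at most $|\Delta_E|^{1/2}$.

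\begin{lemma}\label{lemma:small}
(a) The elements of $\cD$ are units at all primes not above $S'$. For fixed $n$, the sets $\cD$ and $S'$ can be listed in expected time polynomial in $\Delta_F$, $m$ and $\log N_S$.

\noi (b) Let $R$ be a set of places of $F_1$ of even cardinality. Assume that each place in $R$ is nonsplit in $E$ and is either real or above $S$. Then some product of elements of $\cD$ fails to be a local norm from $E$ exactly at the places in $R$.
\end{lemma}

\begin{proof}
(a) For $\delta\in\cD(\fb)$ the integral ideal $\delta\fb^{-1}$ has norm at most $|\Delta_E|^{1/2}$. This gives the first assertion. Every nonzero element of $\fb$ has a conjugate of absolute value at least $\Norm(\fb)^{1/n_1}$. Hence the coordinates of $\delta\in\cD(\fb)$ on an LLL-reduced basis of $\fb$ are $O_n(|\Delta_E|^{1/(2n_1)})$. There are thus only $O_n(|\Delta_E|^{1/2})$ candidates to test for each $\fb$.

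\noi (b) Fix a real place $v_0$ of $F_1$. It is nonsplit in $E$. It suffices to treat $R=\{v_1,v_0\}$ with $v_1\neq v_0$, since the general case follows by taking a product over $v_1\in R\setminus\{v_0\}$.

By class field theory there is a $\delta_0\in F_1^*$ that fails to be a local norm exactly at $v_1$ and $v_0$. At a prime that is inert in $E$, the local norms are the elements of even valuation. Every other prime is the norm of an ideal of $E$. Hence $(\delta_0)=\fb\cdot\Norm_{E/F_1}(\fA)$ for a fractional ideal $\fA$ of $E$. Here $\fb=v_1$ if $v_1$ is an inert prime, and $\fb=(1)$ otherwise.

The lattice $\fA^{-1}\subseteq\bC^{n_1}$ has covolume $2^{-n_1}|\Delta_E|^{1/2}/\Norm(\fA)$. Define $B>0$ by $B^{n_1}=\Norm(\fb)|\Delta_E|^{1/2}$. The polydisc given by $|\delta_0|_v\,y_v\bar y_v\le B$ for all real $v$ has volume $\pi^{n_1}|\Delta_E|^{1/2}/\Norm(\fA)$. This exceeds $2^{2n_1}$ times the covolume, so the polydisc contains a nonzero $y\in\fA^{-1}$. Then $\delta=\delta_0\,y\bar y$ lies in $\cD(\fb)$, and it is a local norm at the same places as $\delta_0$.
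\end{proof}

\begin{prop}\label{prop:even}
If $m$ is even then $\alpha_\chi$ lies in the subgroup of $K(S',m)$ generated by $V_{S'}$ and the elements $\delta^{m/2}$ with $\delta\in\cD$.
\end{prop}

\begin{proof}
We regard the local components of a character as functions on the multiplicative group, using local reciprocity. Let $R$ be the set of places $v$ of $F_1$ that are nonsplit in $E$ and satisfy $(\chi|_{G_{F_1}})_v(-1)\ne0$. These places are real or lie above $S$. If $v$ lies above the place $v'$ of $F$, then
\[
(\chi|_{G_{F_1}})_v(-1)=[F_{1,v}:F_{v'}]\cdot\chi_{v'}(-1),\qquad \chi_{v'}(-1)\in\{0,m/2\}.
\]
So $\Gal(F_1/F)$ acts freely on $R$, and $\sharp R$ is even. Let $\delta$ be the product given by Lemma \ref{lemma:small}(b). Let $\epsilon\colon G_{F_1}\to\{0,m/2\}$ be the character with kernel $G_{F_1(\sqrt\delta)}$, and put $\chi_1=\chi|_{G_{F_1}}+\epsilon$. We have $\epsilon_v(-1)\neq0$ if and only if the Hilbert symbol $(\delta,-1)_v$ is nontrivial, that is, if and only if $v\in R$. Therefore
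\begin{equation}\label{evenlocal}
\chi_{1,v}(-1)=0\qquad\text{for every place $v$ of $F_1$ that is nonsplit in $E$.}
\end{equation}

Let $\bT$ be the norm one torus of $K/K^+$, so that $\bT(K^+)=K^1$. Since $\mu_{2m}\subseteq K^1$, the group $\bT[2m]$ is constant. Identify it with $\bZ/2m\bZ$ by a square root of $\zeta$, and identify $\bT[m]$ with $\bZ/m\bZ$ by $\zeta$. The squaring map $\bT[2m]\to\bT[m]$ becomes reduction modulo $m$. We have the exact Kummer sequence
\[
K^1\longrightarrow\Hom(G_{K^+},\bZ/m\bZ)\stackrel{o}{\longrightarrow}H^1(K^+,\bT)=(K^+)^*/\Norm_{K/K^+}(K^*).
\]
We claim that $o(\chi_1|_{G_{K^+}})=0$. By Hasse's norm theorem this can be checked at each place $u$ of $K^+$. If $u$ splits in $K$ then $H^1(K^+_u,\bT)=0$.

Otherwise the place $v$ of $F_1$ below $u$ is nonsplit in $E$. By \eqref{evenlocal} the character $\chi_{1,v}$ kills the $2$-torsion of $F_{1,v}^*$. So it is divisible by $2$ in the group of $\bQ/\bZ$-valued characters of finite order. In other words, it lifts to a character with values in $\bZ/2m\bZ$. The same then holds for its restriction to $K_u^+$. Its image in $H^1(K_u^+,\bT)$ is therefore divisible by $2$, and this group is killed by $2$. The claim follows.

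Thus $\chi_1|_{G_{K^+}}$ is the image of some $\alpha_1\in K^1$. Over $K$ the torus $\bT$ is the multiplicative group, so $\alpha_1$ is the Kummer generator of $\chi_1|_{G_K}$. The Kummer generator of $\epsilon|_{G_K}$ is $\delta^{m/2}$. Hence $\alpha_\chi=\alpha_1\delta^{m/2}$ modulo $m$-th powers. Both $\alpha_\chi$ and $\delta$ lie in $K(S',m)$, so $\alpha_1\in V_{S'}$.
\end{proof}

\section{Test primes and Selmer groups}
\label{section:selmer}

\subsection{Random primes}

For a number field $E$ put $\vartheta_E(x)=\sum_{\Norm(\fp)\le x}\log\Norm(\fp)$. We need a weak form of the effective prime ideal theorem (\cite{LO}; see also \cite[Thm.\ 5.33]{IK}). There is an absolute constant $c_0$ such that
\begin{equation}\label{pit}
\Big|\vartheta_E(x)-x+\frac{x^\beta}{\beta}\Big|\le\frac{x}{100}\qquad\text{whenever }\log x\ge(2+\log|\Delta_E|)^{c_0}.
\end{equation}
Here $\beta\in(1/2,1)$ is the exceptional real zero of $\zeta_E$, and the term $x^\beta/\beta$ is omitted if there is none.

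\begin{lemma}\label{lemma:inert}
There is an absolute integer constant $c$ with the following property. Let $L/E$ be cyclic of prime degree, let $N\ge1$ be an integer, and let $Y$ be an integer with
\[
Y\ge\max\{2+\log|\Delta_L|,\ \kappa(E),\ \log N\}.
\]
Choose an integer $p$ uniformly in $[1,2^{Y^c}]$. Then with probability at least $Y^{-2c}$, the number $p$ is prime, does not divide $N$, and lies below a prime of $E$ that is inert in $L$.
\end{lemma}

\begin{proof}
Put $x=2^{Y^c}$. If $c$ is large enough then \eqref{pit} applies to both $E$ and $L$. The exceptional term for $E$ is at most $2x^{1-1/Y}\le x/100$, so $\vartheta_E(x)\ge0.98\,x$. An exceptional term for $L$ can only lower $\vartheta_L$, so $\vartheta_L(x)\le1.01\,x$. The primes of $E$ that split in $L$ thus contribute at most $0.505\,x$ to $\vartheta_E(x)$.

Minkowski's bound gives $[E:\bQ]\le Y$. So the primes dividing $N\Delta_L$ contribute at most $2Y^2\le x/100$. The remaining primes are inert in $L$ and contribute at least $0.4\,x$. The primes above a single $p\le x$ contribute at most $[E:\bQ]\log x\le Y^{c+1}$. The probability in question is therefore at least $0.4\,Y^{-c-1}\ge Y^{-2c}$.
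\end{proof}

\begin{definition}
Let $\cF$ be a finite family of cyclic extensions of $E$ of prime degree. A finite set $P$ of primes of $E$ is a \emph{test set} for $\cF$ if for every $L\in\cF$ some prime of $P$ is inert in $L$.
\end{definition}

We shall not try to recognize test sets. Instead each computation will check its own result, and we then appeal to the following lemma.

\begin{lemma}\label{lemma:lasvegas}
Let $E$ and an integer $N\geq1$ be part of the input of a problem. Suppose that a procedure receives in addition the set $P$ of primes of $E$ above finitely many prime numbers not dividing $N$. Suppose that it runs in polynomial time, that it either returns a correct answer or reports failure, and that it does not fail if $P$ is a test set for $\cF$. Then the problem can be solved in expected time polynomial in the length of the input and in
\[
Y_0=\max\Big\{2+\max_{L\in\cF}\log|\Delta_L|,\ \log\sharp\cF,\ \kappa(E),\ \log N\Big\}.
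\]
Neither $\cF$ nor $Y_0$ needs to be known.
\end{lemma}

\begin{proof}
For $Y=2,3,4,\dots$ draw $Y^{2c+2}$ independent random integers from $[1,2^{Y^c}]$. Keep the prime numbers not dividing $N$, and run the procedure with the primes of $E$ above them. Stop at the first success. If $Y\ge Y_0$, then by Lemma \ref{lemma:inert} a given $L\in\cF$ is missed with probability at most $e^{-Y^2}$. So the round fails with probability at most $e^{Y-Y^2}<1/2$. The expected cost of a round is polynomial in $Y$ and the length of the input. Summing over the rounds gives the assertion.
\end{proof}

\subsection{Computing the Selmer group}

Let $F$, $m$, $\ell$, $S$, $K$ and $\zeta$ be as at the beginning of section \ref{section:kummer}. In the rest of this section \emph{polynomial} means polynomial in the length of the input and in $\kappa(K)$. Note that $m\le 2[K:\bQ]$.

Let $\cF_S$ be the family of cyclic extensions of $K$ of degree $\ell$ that are unramified outside $S$. If $s_0$ primes of $K$ lie above $S$, then Kummer theory gives
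\[
\sharp\cF_S\le\sharp K(S,\ell)\le\ell^{\,[K:\bQ]+s_0}h_K.
\]
The exponent of the different at a prime with ramification index $e$ is at most $e-1+\ord(e)$. Hence $|\Delta_L|\le|\Delta_K|^\ell(\ell N_S)^{[L:\bQ]}$ for $L\in\cF_S$. So for $E=K$, $\cF=\cF_S$ and $N=N_S$, the number $Y_0$ of Lemma \ref{lemma:lasvegas} is polynomially bounded.

\begin{prop}\label{prop:selmer}
Given $K$, $m$, $S$ and $L(0,\eta_K)$, one can compute elements of $K^1$ that generate $V_S$ in expected polynomial time.
\end{prop}

\begin{proof}
Only primes above $\ell$ can ramify in $K/K^+$, so the numbers $w$ and $t$ of Lemma \ref{lemma:classnumber} can be computed. We thus know $\sharp C$. Write $\sharp C=\ell^eh$ with $\ell\nmid h$, and let $C_\ell$ be the $\ell$-Sylow subgroup of $C$. We also compute the primes of $K$ above $S$. We now describe a procedure as in Lemma \ref{lemma:lasvegas}.

Let $\fa_1,\dots,\fa_s$ be the generators $\fP/\bar\fP$ of $\cI$ for which $\fP$ lies above $S$ or belongs to $P$. Put
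\[
\Lambda=\{x\in\bZ^s\mid \fa^{hx}\text{ has a generator in }K^1\}.
\]
Then $x\mapsto[\fa^{hx}]$ embeds $\bZ^s/\Lambda$ in $C_\ell$. In particular $\ell^e\bZ^s\subseteq\Lambda$. Membership in $\Lambda$ is decided by Lemma \ref{lemma:powers}.

\medskip\noi\emph{Step 1: finding $\Lambda$.} We start with $\Lambda'=\ell^e\bZ^s$ and enlarge it inside $\Lambda$. Let $x_1,\dots,x_s$ be the Hermite basis of the current lattice $\Lambda'$. Its entries are at most $\ell^e$. By Lemma \ref{lemma:powers} we can compute, modulo $(K^1)^m$, a generator $u_j\in K^1$ of $\fa^{hx_j}$ for each $j$. Let $u_0$ be a generator of $\mu_K$.

Let $W\subseteq\bF_\ell^{s+1}$ be the space of vectors $(b_0,\dots,b_s)$ such that
\[
\sum_{j=1}^s b_jx_j\in\ell\bZ^s\qquad\text{and}\qquad \prod_{j=0}^s u_j^{b_j}\in(K_\fP^*)^\ell\quad\text{for all }\fP\in P.
\]
For $\fP\in P$ with uniformizer $\varpi$, the map
\[
u\longmapsto\Big(\ord_\fP(u)\bmod\ell,\ \ \big(u\varpi^{-\ord_\fP(u)}\big)^{(\Norm(\fP)-1)/\ell}\bmod\fP\Big)
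\]
identifies $K_\fP^*/(K_\fP^*)^\ell$ with $\bZ/\ell\bZ\times\mu_\ell$. So $W$ is found by linear algebra.

If $W=0$ then $\Lambda'=\Lambda$, whatever $P$ may be. Indeed, $\Lambda/\Lambda'$ is an $\ell$-group. If it is nontrivial, there is a $y\in\Lambda\setminus\Lambda'$ with $\ell y=\sum_{j\ge1}b_jx_j\in\Lambda'$, and not all of $b_1,\dots,b_s$ are divisible by $\ell$. A generator $u\in K^1$ of $\fa^{hy}$ satisfies $u^\ell=\prod_{j\ge0}u_j^{b_j}$ for a suitable $b_0$. This gives a nonzero element of $W$.

If $W\neq0$, choose integers $0\le b_j<\ell$ representing a nonzero element of $W$, and put $y=\ell^{-1}\sum_{j\ge1}b_jx_j\in\bZ^s$. If $y\in\Lambda\setminus\Lambda'$, replace $\Lambda'$ by $\Lambda'+\bZ y$ and repeat. Otherwise report failure. There are at most $es$ repetitions, since the initial index is $\ell^{es}$.

Suppose that $P$ is a test set. The element $u=\prod_{j\ge0}u_j^{b_j}$ generates the $\ell$-th power of $\fa^{hy}$. Thus $K(u^{1/\ell})/K$ is unramified outside $\ell$, and every prime of $P$ splits in it. So this extension is trivial. By \eqref{saturated} we get $u\in(K^1)^\ell$, and hence $y\in\Lambda$. If $y$ were in $\Lambda'$, then $b_1=\dots=b_s=0$. In that case $u_0^{b_0}$ would be an $\ell$-th power in $K$, which forces $b_0=0$ because $\ell\mid w$. This is a contradiction, so the step does not fail.

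\medskip\noi\emph{Step 2: checking that $C_\ell$ is generated.} Report failure unless $[\bZ^s:\Lambda]=\ell^e$. A test set generates $\Cl(K)/\Cl(K)^\ell$ by class field theory. By the surjection of Lemma \ref{lemma:classnumber}, the classes of the $\fa_i^h$ then generate $C_\ell$. So this step does not fail for a test set either.

\medskip\noi\emph{Step 3: reading off $V_S$.} Assume that no failure has occurred. Let $U$ be the group generated by the final $u_0,\dots,u_s$. It consists of all $u\in K^1$ whose ideal has the form $\fa^{hx}$. Let $\alpha\in K^1$ represent an element of $V_S$. Then $(\alpha)=\fa^x\fb^m$ with $x\in\bZ^s$ and $\fb\in\cI$. The class of $\fb^h$ lies in $C_\ell$, so by Step 2 we can write $\fb^h=(\gamma)\fa^{hz}$ with $\gamma\in K^1$ and $z\in\bZ^s$. Thus $\alpha^h\gamma^{-m}$ generates $\fa^{h(x+mz)}$ and lies in $U$.

Since $h$ is prime to $m$, this shows that $V_S$ is contained in the image of $U$. Therefore $V_S$ consists of the classes $\prod_ju_j^{b_j}$, with $b\in(\bZ/m\bZ)^{s+1}$, whose valuations at the primes of $P$ vanish modulo $m$. We compute generators for the solutions of this linear system and expand the corresponding products.
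\end{proof}

\subsection{Recognizing a Kummer generator}

Let $\alpha\in K(S,m)$ and let $\fP$ be a prime of $K$ not above $S$, with uniformizer $\varpi$. Define $\lambda_\fP(\alpha)\in\bZ/m\bZ$ by
\[
\zeta^{\lambda_\fP(\alpha)}\equiv\big(\alpha\varpi^{-\ord_\fP(\alpha)}\big)^{(\Norm(\fP)-1)/m}\pmod\fP .
\]
The Frobenius at $\fP$ multiplies $\alpha^{1/m}$ by $\zeta^{\lambda_\fP(\alpha)}$. If $\fP$ has residue degree $f(\fP/\fp)$ over the prime $\fp$ of $F$, it follows that
\begin{equation}\label{frobenius}
\lambda_\fP(\alpha_\chi)=f(\fP/\fp)\,\chi(\sigma_\fp).
\end{equation}

\begin{prop}\label{prop:recognize}
Suppose that we are given elements $\alpha_1,\dots,\alpha_r\in K^*$ whose classes generate a subgroup of $K(S,m)$ containing $\alpha_\chi$, and a procedure for $\fp\mapsto\chi(\sigma_\fp)$. Then a representative of $\alpha_\chi$ can be computed in expected polynomial time.
\end{prop}

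\begin{proof}
We use Lemma \ref{lemma:lasvegas} with the family $\cF_S$ again. Consider the linear map
\[
\lambda\colon(\bZ/m\bZ)^r\longrightarrow(\bZ/m\bZ)^P,\qquad b\longmapsto\Big(\sum_jb_j\lambda_\fP(\alpha_j)\Big)_{\fP\in P}.
\]
Compute generators of its kernel. For each generator $b$, decide whether $\prod_j\alpha_j^{b_j}$ is an $m$-th power in $K$ by factoring $X^m-\prod_j\alpha_j^{b_j}$. Report failure if one of them is not.

Otherwise the $\lambda_\fP$ with $\fP\in P$ separate the elements of the given subgroup. Solve the system $\lambda(b)=(f(\fP/\fp)\chi(\sigma_\fp))_{\fP\in P}$. By \eqref{frobenius} a solution exists, and for every solution $\prod_j\alpha_j^{b_j}$ represents $\alpha_\chi$.

If $\alpha\in K(S,m)$ is nontrivial, then $K(\alpha^{1/m})$ contains a member of $\cF_S$. When $P$ is a test set we therefore have $\lambda_\fP(\alpha)\ne0$ for some $\fP\in P$. So the procedure does not fail in that case.
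\end{proof}

\section{Stickelberger elements and class fields}
\label{section:fields}

\subsection{Computing the zeta value}

Let $F_0$ be totally real and let $K'/F_0$ be an abelian CM extension. Let $\zeta(\sigma,s)$, for $\sigma\in\Gal(K'/F_0)$, be the partial zeta functions formed with the ideals prime to the conductor of $K'/F_0$. We use the integrality theorem of Cassou-Nogu\`es and Deligne--Ribet \cite{CN, DR} for the coefficients of the Stickelberger element:
\begin{equation}\label{integrality}
\sharp\mu_{K'}\cdot\zeta(\sigma,0)\in\bZ .
\end{equation}
Its smoothed form is derived from the integral Eisenstein cocycle in \cite[\S5]{DS}.

\begin{prop}\label{prop:zeta}
Fix $n$. Let $F_0$ be totally real of degree $n$ and let $K/F_0$ be an abelian CM extension whose conductor has finite part $\ff$. Put $Q=\Delta_{F_0}\Norm(\ff)$.

\noi (a) The rational number $L(0,\eta_K)$ can be computed in expected time polynomial in $Q$ and the length of $K$.

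\noi (b) The number $\kappa(K)$ is bounded by a polynomial in $Q$ and $\log|\Delta_K|$.
\end{prop}

\begin{proof}
For a character $\psi$ of $\Gal(K/F_0)$ let $L(s,\psi)$ be its primitive $L$-function and $\ff_\psi$ the finite part of its conductor. Put $Q_\psi=\Delta_{F_0}\Norm(\ff_\psi)\le Q$.

\medskip\noi (a) We have $L(0,\eta_K)=\prod_{\psi\text{ odd}}L(0,\psi)$, and this number is positive by Lemma \ref{lemma:classnumber}. It is therefore enough to compute exactly the algebraic numbers
\[
b(\psi)=w^2L(0,\psi)L(0,\bar\psi)=w^2\pi^{-2n}Q_\psi\,|L(1,\psi)|^2
\]
for odd $\psi$, where $w=\sharp\mu_K$. The second equality is the functional equation.

Let $r$ be the order of $\psi$ and put $\xi=e^{2\pi i/r}$. Apply \eqref{integrality} to the field cut out by $\psi$. It shows that $b(\psi)\in\bZ[\xi]$ and that $\xi\mapsto\xi^a$ maps $b(\psi)$ to $b(\psi^a)$. The traces
\[
\Tr_{\bQ(\xi)/\bQ}\big(\xi^jb(\psi)\big)=\sum_{a\in(\bZ/r\bZ)^*}\xi^{aj}\,b(\psi^a),\qquad 0\le j<r,
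\]
are thus integers, and they determine $b(\psi)$ by linear algebra. They can be found by rounding once each $b(\psi^a)$ is known to within $1/(4r)$.

The decomposition and ramification groups at a prime can be found by testing all elements of $\Gal(K/F_0)$ on $\mathcal O_K$. The prime factors of $\Delta_K$ divide $Q$ and are found by trial division. So we can compute $Q_\psi$ by Artin's formula for the conductor. We can also compute the coefficient $a_k$ of $L(s,\psi)=\sum_ka_kk^{-s}$ in expected time polynomial in $k$ and the length of $K$.

The convexity bound gives $|L(s,\psi)|\ll_nQ(1+|\mathrm{Im}\,s|)^n$ for $\mathrm{Re}\,s\ge1/2$. Moving the line of integration to $\mathrm{Re}\,s=-1/2$, we obtain
\[
\sum_{k\ge1}\frac{a_k}{k}e^{-k/X}=\frac1{2\pi i}\int_{\mathrm{Re}\,s=1}L(1+s,\psi)\Gamma(s)X^s\,ds=L(1,\psi)+O_n(QX^{-1/2})
\]
with an effective constant. Since $|a_k|\ll_nk$, the terms with $k>X^2$ contribute $O_n(Xe^{-X})$. So the first $X^2$ terms give $b(\psi)$ with an error $O_n(w^2Q^3X^{-1/2})$. As $w$ and $r$ are polynomially bounded in $[K:\bQ]$, a polynomially large $X$ suffices.

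\medskip\noi (b) Let $\beta<1$ be a real zero of $\zeta_K$. We may assume that $\beta>1-1/(4\log|\Delta_K|)$. Then $\beta$ is a simple zero by \cite[Lemma 3]{Stark}. A real zero of $L(s,\psi)$ is also one of $L(s,\bar\psi)$, so $\beta$ belongs to a character with $\psi^2=1$. Hence $\zeta_{F'}(\beta)=0$ for a field $F'$ of degree at most $2n$ with $|\Delta_{F'}|\le Q^2$.

By \cite[Lemma 8]{Stark}, either $1-\beta\ge1/(4(2n)!\log|\Delta_{F'}|)$, or $\beta$ is a zero of the zeta function of a quadratic subfield $k$ of $F'$. In the second case the classical effective bound gives $1-\beta\gg|\Delta_k|^{-1}\ge Q^{-2}$.
\end{proof}

\subsection{Construction of the class field}

\begin{proof}[Proof of Theorems \ref{main} and \ref{uniform}]
Write $G$ as a product of cyclic groups of prime power order. Then $H$ is the tensor product over $F$ of the corresponding cyclic extensions, and there are at most $\log_2[H:F]$ of them. The tensor product, its $G$-action and a primitive element can be computed in polynomial time. We may thus assume that $G=\bZ/m\bZ$, with $m$ a power of $\ell$.

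Let $\chi\colon G_F\to G$ be the character defining $H$. Add the primes above $\ell$ to $S$, and let $K=F(\mu_M)$ be as in section \ref{section:kummer}. The order $\mathcal O_F[\mu_M]$ is maximal away from $\ell$. So $\mathcal O_K$ can be computed in time polynomial in $m$ and $\log\Delta_F$.

In Theorem \ref{uniform} the value $L(0,\eta_K)$ is given, and the running time may depend on $\kappa(K)$. In Theorem \ref{main} we apply Prop.\ \ref{prop:zeta} with $F_0=F$. The finite part of the conductor of $K/F$ divides $M$, so $Q\le\Delta_FM^n$. Thus both the time to compute $L(0,\eta_K)$ and the number $\kappa(K)$ are polynomially bounded in $\Delta_F$ and $m$.

If $m$ is odd, compute generators of $V_S$ by Prop.\ \ref{prop:selmer}. This group contains $\alpha_\chi$ by Prop.\ \ref{prop:odd}. If $m$ is even, which happens only in Theorem \ref{main}, compute $\cD$ and $S'$ by Lemma \ref{lemma:small}(a) and replace $S$ by $S'$. Then compute generators of the Selmer group and adjoin the elements $\delta^{m/2}$ for $\delta\in\cD$. The resulting group contains $\alpha_\chi$ by Prop.\ \ref{prop:even}. In both cases Prop.\ \ref{prop:recognize} gives a representative $\alpha$ of $\alpha_\chi$.

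An irreducible factor of $X^m-\alpha$ over $K$ defines the field $L=K(\alpha^{1/m})=HK$, which is abelian over $F$. It remains to locate $H$ in $L$. Compute an integral generator $\theta$ of $L/F$ and the group $\Gal(L/F)$. Let $N$ be $N_S$ times the absolute norm of the discriminant of $\theta$ over $F$. For $\fp\nmid N$, the Frobenius at $\fp$ is the unique $\tau\in\Gal(L/F)$ with $\tau\theta\equiv\theta^{\Norm(\fp)}$ modulo $\fp$. So it can be computed, and we know that $\chi(\tau)=\sigma_\fp$.

Apply Lemma \ref{lemma:lasvegas} with $E=F$ and with the family of subextensions of $L/F$ of prime degree. The procedure reports failure unless the Frobenius elements of the primes in $P$ generate $\Gal(L/F)$. They do generate it if $P$ is a test set. The family has at most $[L:F]$ members, and $\kappa(F)\le\kappa(K)$ because $\zeta_K/\zeta_F$ is entire. We therefore obtain $\chi$ as an explicit map $\Gal(L/F)\to G$ in expected polynomial time. The field $H$ is the fixed field of its kernel, and $\chi$ identifies $\Gal(H/F)$ with $G$.
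\end{proof}

\begin{proof}[Proof of Corollary \ref{cyclotomic}]
We have $\log\Delta_F\le f\log f$. Each field $K_j=F(\mu_{m_j})$ is abelian over $\bQ$ with conductor dividing $fm_j$. Apply Prop.\ \ref{prop:zeta} with $F_0=\bQ$, and then Theorem \ref{uniform}.
\end{proof}

\begin{remark}\label{remark:oracle}
In Theorem \ref{main} the procedure for $\sigma_\fp$ can be replaced by a finite table. Let $\Sigma$ consist of $S$, the real places, and the primes of norm at most $2^{n^2}\Delta_F^{1/2}$. Suppose that for $v\in\Sigma$ the local reciprocity map $\rec_v\colon F_v^*\to G$ is given by its values on generators of $F_v^*$ modulo $\sharp G$-th powers. For $\fp\notin\Sigma$, LLL reduction yields a nonzero $x\in\fp$ with $\Norm(x\fp^{-1})\le2^{n^2}\Delta_F^{1/2}$. The reciprocity law gives
\[
\sigma_\fp=\prod_{v\in\Sigma}\rec_v(x)^{-1}.
\]
Only discrete logarithms modulo $\sharp G$ are needed to evaluate $\rec_v(x)$. They are obtained from a power residue symbol and, at primes dividing $\sharp G$, from the filtration of the local units. All of this fits within the time bound of the theorem.
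\end{remark}

\begin{remarks}\label{remarks:final}
(a) The Gross--Stark units of the cyclotomic extension $K/F$ lie in $K^1$, and their ideals are relations in $C$. For $F=\bQ$ they come from Gauss sums, and the ideal of a Kummer generator can be written down directly. For general $F$, Step 1 in the proof of Prop.\ \ref{prop:selmer} takes the place of that formula. It needs only the order of $C$, so neither the Brumer--Stark theorem nor the class number or the units of $K^+$ are used.

\noi (b) Random bits are used in two places: to factor polynomials over finite fields, and to draw the test sets of Lemma \ref{lemma:lasvegas}.

\noi (c) Our construction realizes $\bZ/m\bZ$ inside the torsion of a torus whose real points are compact. Complex conjugation acts trivially on the torsion of such a torus. If $F$ has a complex place, it acts nontrivially on the module induced from $\bZ/m\bZ$ to $G_\bQ$. So the method does not apply to such fields, and we do not know whether Theorem \ref{main} holds for them.
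\end{remarks}

\begin{thebibliography}{99}

\bibitem{AKS} M.~Agrawal, N.~Kayal, N.~Saxena, \emph{PRIMES is in P}, Ann.\ of Math.\ 160 (2004), 781--793.

\bibitem{BFHP} J.-F.~Biasse, C.~Fieker, T.~Hofmann, A.~Page, \emph{Norm relations and computational problems in number fields}, J.\ Lond.\ Math.\ Soc.\ 105 (2022), 2373--2414.

\bibitem{BS} J.-F.~Biasse, F.~Song, \emph{An efficient quantum algorithm for computing $S$-units and its applications}, arXiv:2510.02280.

\bibitem{BPW} K.~de Boer, A.~Pellet-Mary, B.~Wesolowski, \emph{Rigorous methods for computational number theory}, arXiv:2512.01588.

\bibitem{BL} J.~Buchmann, H.~W.~Lenstra, Jr., \emph{Approximating rings of integers of number fields}, J.\ Th\'eor.\ Nombres Bordeaux 6 (1994), 221--260.

\bibitem{BK} J.~Buhler, N.~Koblitz, \emph{Lattice basis reduction, Jacobi sums and hyperelliptic cryptosystems}, Bull.\ Austral.\ Math.\ Soc.\ 58 (1998), 147--154.

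\bibitem{BLP} J.~Buhler, H.~W.~Lenstra, Jr., C.~Pomerance, \emph{Factoring integers with the number field sieve}, in: Lecture Notes in Math.\ 1554, Springer, 1993, 50--94.

\bibitem{CN} P.~Cassou-Nogu\`es, \emph{Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques}, Invent.\ Math.\ 51 (1979), 29--59.

\bibitem{CS} H.~Cohen, P.~Stevenhagen, \emph{Computational class field theory}, in: Algorithmic Number Theory, MSRI Publ.\ 44, 2008; arXiv:0802.3843.

\bibitem{DK} S.~Dasgupta, M.~Kakde, \emph{Brumer--Stark units and explicit class field theory}, Duke Math.\ J.\ 173 (2024).

\bibitem{DS} S.~Dasgupta, M.~Spie{\ss}, \emph{The Eisenstein cocycle, partial zeta values and Gross--Stark units}, arXiv preprint, November 2014.

\bibitem{DR} P.~Deligne, K.~Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent.\ Math.\ 59 (1980), 227--286.

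\bibitem{EH} K.~Eisentr\"ager, S.~Hallgren, \emph{Algorithms for ray class groups and Hilbert class fields}, Proc.\ ACM--SIAM Symposium on Discrete Algorithms, 2010.

\bibitem{Fieker} C.~Fieker, \emph{Computing class fields via the Artin map}, Math.\ Comp.\ 70 (2001), 1293--1303.

\bibitem{GS} C.~Gentry, M.~Szydlo, \emph{Cryptanalysis of the revised NTRU signature scheme}, EUROCRYPT 2002, Lecture Notes in Comput.\ Sci.\ 2332, 299--320.

\bibitem{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic Number Theory}, Amer.\ Math.\ Soc.\ Colloq.\ Publ.\ 53, 2004.

\bibitem{Kirchner} P.~Kirchner, \emph{Algorithms on ideal over complex multiplication order}, arXiv:1602.09037.

\bibitem{LO} J.~C.~Lagarias, A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic Number Fields (Durham, 1975), Academic Press, 1977, 409--464.

\bibitem{LLL} A.~K.~Lenstra, H.~W.~Lenstra, Jr., L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math.\ Ann.\ 261 (1982), 515--534.

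\bibitem{Lenstra} H.~W.~Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull.\ Amer.\ Math.\ Soc.\ 26 (1992), 211--244.

\bibitem{LS} H.~W.~Lenstra, Jr., A.~Silverberg, \emph{Testing isomorphism of lattices over CM-orders}, SIAM J.\ Comput.\ 48 (2019); arXiv:1706.07373.

\bibitem{Roblot} X.-F.~Roblot, \emph{Stark's conjectures and Hilbert's twelfth problem}, Experiment.\ Math.\ 9 (2000), 251--260.

\bibitem{RX} M.~Roset, P.~Xu, \emph{Explicit class field theory for totally real fields via $p$-adic $\zeta$-functions}, arXiv:2612.00415.

\bibitem{Shyr} J.-M.~Shyr, \emph{On some class number relations of algebraic tori}, Michigan Math.\ J.\ 24 (1977), 365--377.

\bibitem{Stark} H.~M.~Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent.\ Math.\ 23 (1974), 135--152.

\end{thebibliography}

\end{document}
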